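\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sU}{\mathsf{U}}

\title[Occupation time large deviations of SSEP]{Occupation Time Large Deviations of SSEP from a Half-space Pfaffian}
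\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, at every density, the large deviation rate function for the occupation time of a site in the one-dimensional symmetric simple exclusion process. Since 1992 this function has been known as the value of a variational problem. We work first with the half-space process fed by a reservoir, where a Pfaffian identity gives a Fredholm formula for the number of injected particles at any finite time, and then pass to the full line by folding. The same formula proves the predicted large deviations of the current in the semi-infinite system, extends them to a weakly coupled reservoir, and gives the exact decay constant for the probability that a site stays empty.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
In the symmetric simple exclusion process (SSEP) on $\Z$, neighbouring sites exchange their contents at rate $1$. Start the process $\eta_s$ from the Bernoulli product measure of density $\rho$, and let
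\[T_t=\int_0^t\eta_s(0)\,\dd s\]
be the occupation time of the origin. Because particles return many times, $T_t$ has anomalous fluctuations. Kipnis \cite{Kip87} proved that they are Gaussian of order $t^{3/4}$. Arratia \cite{Arr85} showed that $-\log\PP(T_t=0)$ is of order $\sqrt t$. Landim \cite{Lan92} then proved a large deviation principle for $T_t/t$ at speed $\sqrt t$, whose rate function is the infimum of a hydrodynamic action over space-time density profiles.

The corresponding rate function is explicit for independent random walks \cite{CG84} and for SSEP in two dimensions \cite{CLL04}. For SSEP in one dimension we know of no formula, even a conjectural one. The variational problem has been studied in limiting regimes by Smith and Meerson \cite{SM24} and, for the event $T_t=0$, by Meerson, Vilenkin and Krapivsky \cite{MVK14}.

More is known about currents. On the full line their large deviations were found from the Bethe ansatz by Derrida and Gerschenfeld \cite{DG09}, see also \cite{IMS21}, and later from macroscopic fluctuation theory \cite{MMS22}. For the half-line in contact with a reservoir, Grabsch, Moriya, Mallick, Sasamoto and B\'enichou \cite{GMMSB24} obtained the cumulant generating function of the current, and with it the decay constant of $\PP(T_t=0)$, see also \cite{SSJS24}. These two works are the closest to ours. Both argue within macroscopic fluctuation theory and are not rigorous.

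Exact results for asymmetric exclusion in half-space take the form of Pfaffians \cite{BBCW18,He24,GdGMW25}. Our starting point is the process studied by de Gier, Mead, Remenik and Wheeler \cite{dGMRW25}, in which particles enter at the boundary and never leave. For total asymmetry they write the transition probability, and the law of the number of particles, as Pfaffians built on the Schur--Stembridge kernel. They then reach a Fredholm formula by taking a ratio of Pfaffians and inverting a skew-symmetric form.

We study the same process with symmetric jumps, where a ratio of Pfaffians built on the same kernel appears. The link with occupation times is that the injection rate acts as the Laplace variable for the occupation time of the boundary site. A formula valid for all injection rates therefore contains the whole law of that occupation time.

\subsection{Main results}
Consider SSEP on $\N=\{1,2,\dots\}$, started empty, in which a particle is created at rate $r$ at site $1$ whenever that site is vacant. Let $N_t$ be the number of particles at time $t$. Throughout the paper
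\[G_t(\rho)=\E\big[(1-\rho)^{N_t}\big],\qquad \mu=1-2\rho,\qquad \chi=1-\mu^2=4\rho(1-\rho).\]
On $L^2(0,t)$ define the function $e_r(y)=\e^{-ry}$ and the integral operators with kernels
\begin{equation}\label{eq:SM}
S(y,y')=r\e^{-r(y-y')}\ind_{y'<y},\qquad M(y,y')=\e^{-y-y'}I_0\big(2\sqrt{yy'}\big),
\end{equation}
where $I_0$ is the modified Bessel function. The first result is exact at finite time.

\begin{thm}[Theorem~\ref{thm:fredholm} in the main text]
For all $r,t>0$ and $\rho\in\C$ we have $G_t(\rho)^2=\det(I-K)_{L^2(0,t)}$, where
\begin{equation}\label{eq:K}
K=\chi\,SMS^*+\frac{\chi r}{2}(I-S)MS^*+2\rho r\,|e_r\rangle\langle e_r|.
\end{equation}
\end{thm}

All our limits are expressed through one function. For $\Gamma\in(0,\infty]$ and $\rho\in(-\infty,1)$ let
\begin{equation}\label{eq:Psi}
\begin{split}
\Psi_\Gamma(\rho)&=\int_0^1\psi_\Gamma(\rho,\tau)\,\dd\tau,\\
\psi_\Gamma(\rho,\tau)&=\frac1{4\pi}\int_\R\log\Big(1-\frac{\chi\,\e^{-\tau k^2}}{1+k^2/\Gamma^2}\Big)\dd k-\kappa\,\ind_{\rho>1/2},
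\end{split}
\end{equation}
where, for $0<\rho<1$, $\kappa$ is the unique non-negative solution of
\begin{equation}\label{eq:kappa}
(1-\kappa^2/\Gamma^2)\,\e^{-\tau\kappa^2}=\chi.
\end{equation}
In particular
\[\Psi_\infty(\rho)=\frac1{2\pi}\int_\R\log\big(1-\chi\,\e^{-k^2}\big)\dd k-2\sqrt{\log(1/\chi)}\;\ind_{\rho>1/2}.\]

For the second result, start SSEP on $\N$ from the Bernoulli measure of density $\rho\in[0,1]$. Let particles enter at site $1$ at rate $r\rho_b$ and leave from it at rate $r(1-\rho_b)$, where $\rho_b\in[0,1]$. Let $Q_t$ be the net number of particles that have entered by time $t$.

\begin{thm}[See Theorem~\ref{thm:half} and Corollary~\ref{cor:current} in the main text]\label{thm:introcurrent}
Suppose that $r=r(t)$ is bounded and that $r\sqrt t\to\Gamma\in(0,\infty]$. Then for all $\lambda\in\R$
\begin{equation}\label{eq:current}
\lim_{t\to\infty}\frac1{\sqrt t}\log\E\big[\e^{\lambda Q_t}\big]=\Psi_\Gamma(-\omega),
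\end{equation}
where $1+\omega=\big(1+\rho_b(\e^\lambda-1)\big)\big(1+\rho(\e^{-\lambda}-1)\big)$. Moreover, for SSEP on $\Z$ at density $\rho\in(0,1)$,
\begin{equation}\label{eq:persistence}
\lim_{t\to\infty}\frac1{\sqrt t}\log\PP(T_t=0)=2\Psi_\infty(\rho).
\end{equation}
\end{thm}

A fixed rate $r$ corresponds to $\Gamma=\infty$, and in this case the theorem proves the predictions of \cite{GMMSB24}. Finite $\Gamma$ describes a weakly coupled reservoir. It is this case that leads to our principal result.

\begin{thm}[Theorem~\ref{thm:occupation} in the main text]
For SSEP on $\Z$ at density $\rho\in(0,1)$, the limit $F_\rho(\lambda)=\lim_{t\to\infty}t^{-1/2}\log\E[\e^{\lambda T_t/\sqrt t}]$ exists for all $\lambda\in\R$ and is given by $F_\rho(0)=0$ and
\begin{equation}\label{eq:F}
F_\rho(\lambda)=\begin{cases}2\Psi_{|\lambda|/2}(\rho)&\text{if }\lambda<0,\\[2pt]
\lambda+2\Psi_{\lambda/2}(1-\rho)&\text{if }\lambda>0.\end{cases}
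\end{equation}
The variable $T_t/t$ satisfies a large deviation principle at speed $\sqrt t$ with rate function $\mathcal I_\rho(a)=\sup_{\lambda\in\R}\{\lambda a-F_\rho(\lambda)\}$.
\end{thm}

The proof does not use \cite{Lan92}. Since rate functions are unique, it evaluates the variational problem of that paper.

The Fredholm formula is derived in Section~\ref{sec:pfaffian}. Its asymptotic analysis is needed only for small $\rho$, because the zeros of $G_t$ are real (Section~\ref{sec:model}) and this allows the limit to be continued analytically (Section~\ref{sec:ld}). On the full line we have no exact formula. We show instead, in Section~\ref{sec:folding}, that at exponential order $\sqrt t$ the line may be replaced by two independent half-lines.

\section{SSEP with a source}\label{sec:model}

\subsection{Model outline}
Let $\Lambda\subseteq\Z$ be an interval, and let $B\subseteq\Lambda$ consist of one or two sites. We use the stirring construction. Every site initially carries its own label, and the labels at the ends of each bond of $\Lambda$ are exchanged at the times of a Poisson process of rate $1$. Giving the labels independent Bernoulli($\rho$) values produces the stationary SSEP $\eta_s$ on $\Lambda$, whose expectation we denote by $\E_\rho$.

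At each site of $B$ place a further independent Poisson clock of rate $r$. When it rings, the label at that site becomes \emph{marked}, and it stays marked. Let $\zeta_t(x)$ be the indicator that the label at $x$ at time $t$ is marked, and put
\[N_t=\sum_{x\in\Lambda}\zeta_t(x),\qquad G^{\Lambda,B}_t(\rho)=\E\big[(1-\rho)^{N_t}\big].\]
Then $\zeta_t$ is SSEP started empty with a source of rate $r$ at each site of $B$, so $G_t=G_t^{\N,\{1\}}$. Since $N_t$ is at most the number of rings, $G_t^{\Lambda,B}$ is entire.

\begin{lm}\label{lm:dictionary}
For $\rho\in[0,1]$,
\begin{equation}\label{eq:laplace}
G^{\Lambda,B}_t(\rho)=\E_\rho\Big[\exp\Big(-r\int_0^t\sum_{x\in B}\eta_s(x)\,\dd s\Big)\Big].
\end{equation}
In the setting of Theorem~\ref{thm:introcurrent}, $\E[\e^{\lambda Q_t}]=G_t(-\omega)$.
\end{lm}

\begin{proof}
Both sides of \eqref{eq:laplace} equal the probability that no label of value $1$ has been marked by time $t$. For the second claim, realize the reservoir by giving the label at site $1$ a fresh Bernoulli($\rho_b$) value at every ring. Then $Q_t$ is the sum, over marked labels, of the final value minus the initial value. Given the Poisson processes, these $2N_t$ values are independent.
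\end{proof}

\subsection{Zeros of the generating function}
A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. By Hurwitz's theorem, stability survives limits and real specializations of a variable, provided that the result is not identically zero. We use two facts from Borcea, Br\"and\'en and Liggett \cite[Section 4]{BBL09}. Let $f$ be a real stable polynomial of degree at most one in each variable.
\begin{enumerate}
\item[(S1)] If $\tilde f$ is obtained by interchanging two variables of $f$, then every convex combination of $f$ and $\tilde f$ is stable.
\item[(S2)] At every real point, $f\,\partial_x\partial_yf\le\partial_xf\,\partial_yf$.
\end{enumerate}
The next lemma is a standard consequence.

\begin{lm}\label{lm:stable}
If $\Lambda$ is finite, $r\ge0$ and $\zeta_0$ is any deterministic configuration, then $\E\big[\prod_xz_x^{\zeta_t(x)}\big]$ is stable.
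\end{lm}

\begin{proof}
The initial polynomial is a monomial. The evolution generated by a single bond preserves stability by (S1). The evolution generated by a single source at $x$ fills $x$ with some probability. This amounts to multiplying by a new variable $z_*$, applying (S1) to $z_x$ and $z_*$, and setting $z_*=1$. The Trotter product formula completes the proof.
\end{proof}

\begin{prop}\label{prop:continuation}
Let $(\Lambda,B)$ be $(\N,\{1\})$ or $(\Z,\{0,1\})$, let $r=r(t)$ be arbitrary, and let $f$ be real-analytic on $(-\infty,1)$. If $t^{-1/2}\log G_t^{\Lambda,B}(\rho)\to f(\rho)$ as $t\to\infty$ for all $\rho$ in some interval $(0,\rho_0)$, then the same holds for all $\rho<1$.
\end{prop}

\begin{proof}
Let $\Omega=\C\setminus[1,\infty)$. On a finite interval, Lemma~\ref{lm:stable} shows that $\E[z^{N_t}]$ has only real zeros, which cannot be positive. The generating function therefore equals $\prod_i(1-\rho q_i)$, with $q_i\in[0,1]$ and $\sum_iq_i=\E[N_t]$. Its logarithm is analytic in $\Omega$, and on each compact subset it is bounded by $C\,\E[N_t]$, where $C$ depends only on the subset.

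Now let finite intervals increase to $\Lambda$. Almost surely there are arbitrarily distant bonds with no exchange before time $t$, so $N_t$ is eventually unchanged. By dominated convergence and Montel's theorem, the analyticity and the bound pass to $\Lambda$. There $\E[N_t]=O(\sqrt t)$ uniformly in $r$, since each label performs a simple random walk and must reach $B$ in order to be marked. The functions $t^{-1/2}\log G_t^{\Lambda,B}$, $t\ge1$, are thus locally bounded in $\Omega$. By Vitali's theorem they converge to an analytic function, which must agree with $f$ on $(-\infty,1)$.
\end{proof}

\section{Half-space Pfaffian formulas}\label{sec:pfaffian}

\subsection{Discrete time}
We discretize \eqref{eq:laplace}, using a different parameter $a_j$ for each time step. Fix $\rho\in[0,1]$. On signed measures on $\{0,1\}^n$, let $P_x$ exchange sites $x$ and $x+1$, and let $\Theta$ be multiplication by $r(1-2\eta(1))$. Put
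\[\sR_x(w)=\frac{1+wP_x}{1+w},\qquad\sK(a)=1+a\Theta,\]
and, for $1\le j\le n$,
\[\sU_j=\sR_{n-j}(a_j+a_n)\cdots\sR_2(a_j+a_{j+2})\,\sR_1(a_j+a_{j+1})\,\sK(a_j).\]
With $|\nu\rangle$ the Bernoulli($\rho$) product measure and $\langle1|$ the total mass, define
\[Z_n(a_1,\dots,a_n)=\langle1|\,\sU_n\cdots\sU_1\,|\nu\rangle.\]
For positive parameters, step $j$ collects the weight $1+ra_j(1-2\eta(1))$ and then sweeps through the bonds from left to right, making random exchanges. Thus $Z_0=1$, $Z_1(a)=1+r\mu a$ and
\begin{equation}\label{eq:Z2}
Z_2(a,b)=(1+r\mu a)(1+r\mu b)+\frac{\chi r^2ab}{1+a+b}.
\end{equation}

The function $Z_n$ is a six-vertex partition function on a triangle. The following identity is the rational form of the Pfaffian formulas in \cite{BFK23,GdGMW25}, which extend one of Kuperberg \cite{Kup02}. We include the interpolation proof in our normalization.

\begin{prop}\label{prop:pfaffian}
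For even $n$,
\begin{equation}\label{eq:pfaffian}
Z_n=\Pf\Big[\frac{a_i-a_j}{a_i+a_j}\,Z_2(a_i,a_j)\Big]_{1\le i,j\le n}\Big/\,\Pf\Big[\frac{a_i-a_j}{a_i+a_j}\Big]_{1\le i,j\le n}.
\end{equation}
\end{prop}

\begin{proof}
We show that for all $n\ge2$, odd or even, $Z_n$ has the following properties.
\begin{enumerate}
\item[\textbf{(i)}] $Z_n\prod_{i<j}(1+a_i+a_j)$ is a symmetric polynomial of degree at most $n$ in each variable.
\item[\textbf{(ii)}] $Z_n=Z_{n-1}$ at $a_n=0$, and $Z_n=(1-r^2a_n^2)Z_{n-2}$ at $a_{n-1}=-a_n$.
\item[\textbf{(iii)}] For distinct positive $a_i$, $c^{-n}Z_n(ca_1,\dots,ca_n)\to\prod_i(r\mu a_i)$ as $c\to\infty$.
\end{enumerate}

The degree bound holds because $a_i$ occurs in $n-1$ factors $\sR$ and in one factor $\sK$. Symmetry comes from the Yang--Baxter and reflection equations
\begin{align}
\sR_x(u)\sR_{x+1}(u+v)\sR_x(v)&=\sR_{x+1}(v)\sR_x(u+v)\sR_{x+1}(u),\label{eq:YB}\\
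\sR_1(a-b)\sK(a)\sR_1(a+b)\sK(b)&=\sK(b)\sR_1(a+b)\sK(a)\sR_1(a-b).\label{eq:RE}
\end{align}
Both are checked by expansion, the second using that $\Theta^2=r^2$ and that $\Theta$ commutes with $P_1\Theta P_1$. Let a prime denote the interchange of $a_j$ and $a_{j+1}$, and put $d=a_{j+1}-a_j$. For $i<j$, equation \eqref{eq:YB} gives $\sU_i'\sR_{j-i+1}(d)=\sR_{j-i}(d)\sU_i$. One use of \eqref{eq:RE} and $n-j-1$ uses of \eqref{eq:YB} give $\sU'_{j+1}\sU'_j\sR_1(d)=\sR_{n-j}(d)\sU_{j+1}\sU_j$. Finally $\sR_{n-j}(d)$ commutes with $\sU_i=\sU_i'$ for $i\ge j+2$. Hence
\[\sU'_n\cdots\sU'_1\,\sR_j(d)=\sR_{n-j}(d)\,\sU_n\cdots\sU_1.\]
Every $\sR_x$ fixes $|\nu\rangle$ and $\langle1|$, so \textbf{(i)} follows.

If $a_n=0$, then $\sU_n=1$. For $j=n-1,\dots,1$ in turn, the leftmost factor of $\sU_j$ commutes with everything that remains on its left, and is absorbed by $\langle1|$. This leaves $Z_{n-1}$. If $a_{n-1}=-a_n$, then $\sU_n\sU_{n-1}=1-r^2a_n^2$, and the two leftmost factors of each other $\sU_j$ are absorbed in the same way. This proves \textbf{(ii)}. As $c\to\infty$ every exchange takes place, so the $n$ weights are collected from $n$ different labels. This proves \textbf{(iii)}.

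Let $\widetilde Z_n$ be the right hand side of \eqref{eq:pfaffian} for even $n$, and put $\widetilde Z_n=\widetilde Z_{n+1}|_{a_{n+1}=0}$ for odd $n$. In the odd case the last column of the numerator has the polynomial entries $1+r\mu a_i$. In both cases the numerator times $\prod_{i<j\le n}(a_i+a_j)(1+a_i+a_j)$ is an antisymmetric polynomial, and $\widetilde Z_n=O(a_1)$ as $a_1\to\infty$. Together with \eqref{eq:schur} this gives \textbf{(i)} for $\widetilde Z_n$. For even $n$, comparing the residues of the two Pfaffians at $a_{n-1}=-a_n$ gives the second relation in \textbf{(ii)}, because $Z_2(-a,a)=1-r^2a^2$. The remaining cases of \textbf{(ii)} follow by setting variables to zero. Property \textbf{(iii)} is immediate from \eqref{eq:Z2}.

We have $Z_n=\widetilde Z_n$ for $n=0,1$, and we proceed by induction. By \textbf{(i)} and \textbf{(ii)}, the polynomial $(Z_n-\widetilde Z_n)\prod_{i<j}(1+a_i+a_j)$ is divisible by $\prod_ia_i\prod_{i<j}(a_i+a_j)$. The latter has degree $n$ in each variable, so the quotient is a constant. It vanishes by \textbf{(iii)}.
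\end{proof}

\subsection{Fredholm formula}
To let $n\to\infty$ in \eqref{eq:pfaffian}, we must invert the skew-symmetric matrix in the denominator. In \cite{dGMRW25} the analogous step is a skew-biorthogonalization problem. Here it can be done explicitly, because the Schur--Stembridge matrix is a rank-one perturbation of a rescaled Cauchy matrix.

\begin{lm}\label{lm:finite det}
Let $n$ be even and $a_1,\dots,a_n>0$. Put $v_i=\sqrt{2a_i}$, and let $D$ be the lower-triangular matrix with $D_{ii}=a_i$ and $D_{ij}=v_iv_j$ for $i>j$. Then
\begin{equation}\label{eq:finite det}
Z_n^2=\det\Big(I+r\mu\,vv^T+r^2DD^T-\chi r^2\big(D+\tfrac12\big)M_nD^T\Big),
\end{equation}
where $M_n=\int_0^\infty\e^{-s}\,\e^{-sD}vv^T\e^{-sD^T}\dd s$.
\end{lm}

\begin{proof}
By continuity we may take the $a_i$ distinct. From \eqref{eq:Z2} and $\mu^2+\chi=1$,
\[\frac{a_i-a_j}{a_i+a_j}Z_2(a_i,a_j)+(1+r\mu a_i)(1+r\mu a_j)=2a_i\,C_{ij}(r),\]
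where
\[C_{ij}(r)=\frac{1+r^2a_ia_j}{a_i+a_j}+r\mu-\chi r^2\,\frac{(a_i+\frac12)a_j}{1+a_i+a_j}.\]
The case $r=0$ corresponds to the denominator of \eqref{eq:pfaffian}. Hence \eqref{eq:rank one} gives $Z_n^2=\det C(r)/\det C(0)$.

Note that $D+D^T=vv^T$. If $w$ is a real left eigenvector of $D$ with eigenvalue $a_i$, then $(w\cdot v)^2=2a_i|w|^2\ne0$. We can therefore write $D=X\diag(a_1,\dots,a_n)X^{-1}$ with the columns of $X$ summing to $v$. For $c\ge0$,
\[X\Big[\frac1{c+a_i+a_j}\Big]_{i,j}X^T=\int_0^\infty\e^{-cs}\,\e^{-sD}vv^T\e^{-sD^T}\dd s.\]
This is $M_n$ for $c=1$. For $c=0$ it is $I$, since the integrand is then the derivative of $-\e^{-sD}\e^{-sD^T}$. So $XC(0)X^T=I$, and $XC(r)X^T$ is the matrix in \eqref{eq:finite det}.
\end{proof}

\begin{thm}\label{thm:fredholm}
For $r,t>0$ and $\rho\in\C$, we have $G_t(\rho)^2=\det(I-K)_{L^2(0,t)}$ with $K$ given by \eqref{eq:K}.
\end{thm}

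\begin{proof}
Both sides are entire in $\rho$, so let $\rho\in[0,1]$. Take all $a_i=t/(2n)$ and let $n\to\infty$ through even values.

Assign step $j$ to time $jt/n$. The exchange times on any fixed finite set of bonds converge to independent Poisson processes of rate $1$ on $[0,t]$. In the limit some bond is almost surely unused, and the exchanges on its left occur at distinct times. The product of the weights is bounded by $\e^{rt/2}$. Therefore, by \eqref{eq:laplace},
\[Z_n\longrightarrow\E_\rho\Big[\exp\Big(\frac r2\int_0^t(1-2\eta_s(1))\,\dd s\Big)\Big]=\e^{rt/2}G_t(\rho).\]

Identify $\R^n$ isometrically with the step functions on $n$ equal subintervals of $(0,t)$. Then $v$ is the constant function $1$, and $D$ is the compression of the Volterra operator $Vf(y)=\int_0^yf$. So $D\to V$ in Hilbert--Schmidt norm, and $DD^T\to VV^*$ in trace norm. The operators $\e^{-sD}$ are contractions, because $D+D^T\ge0$. By dominated convergence, $M_n$ converges in trace norm to $\int_0^\infty\e^{-s}|\e^{-sV}1\rangle\langle\e^{-sV}1|\,\dd s$. Summing the exponential series gives $(\e^{-sV}1)(y)=J_0(2\sqrt{sy})$, and Weber's integral
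\[\int_0^\infty\e^{-s}J_0(2\sqrt{sy})\,J_0\big(2\sqrt{sy'}\big)\,\dd s=\e^{-y-y'}I_0\big(2\sqrt{yy'}\big)\]
identifies the limit as $M$. Using $V+V^*=|1\rangle\langle1|$, the limit of \eqref{eq:finite det} reads
\[\e^{rt}G_t(\rho)^2=\det\Big((I+rV)(I+rV^*)-2\rho r\,|1\rangle\langle1|-\chi r^2\big(V+\tfrac12\big)MV^*\Big).\]
We divide this identity by its value at $\rho=0$. The result follows from $(I+rV)^{-1}=I-S$, $rV(I+rV)^{-1}=S$ and $(I-S)1=e_r$.
\end{proof}

\section{Large deviations}\label{sec:ld}

\subsection{Preliminaries}
The integral in \eqref{eq:Psi} has a corner at $\rho=1/2$. The term containing $\kappa$ removes it.

\begin{lm}\label{lm:analytic}
The function $\Psi_\Gamma(\rho)$ is jointly real-analytic for $\rho<1$ and $0<\Gamma<\infty$, and $\Psi_\infty$ is real-analytic on $(-\infty,1)$. For $0<\rho<1$ we have $\Psi_\Gamma(\rho)=-\rho\Gamma+o(\Gamma)$ as $\Gamma\to0$.
\end{lm}

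\begin{proof}
Let $\Gamma<\infty$ and $\tau\in[0,1]$. For $\rho<1/2$ we have $\chi<1$ and analyticity is clear, so assume $0<\rho<1$. The function $\Phi(x)=(1-x/\Gamma^2)\e^{-\tau x}$ has negative derivative on $(-\infty,\Gamma^2]$, and \eqref{eq:kappa} says that $1-\Phi(\kappa^2)=\mu^2$. Thus $\tilde\kappa=\operatorname{sgn}(\mu)\kappa$ solves
\[\tilde\kappa\sqrt{(1-\Phi(\tilde\kappa^2))/\tilde\kappa^2}=\mu.\]
The left hand side is analytic with positive derivative for $|\tilde\kappa|<\Gamma$. Hence $\tilde\kappa$ is analytic in $(\rho,\Gamma,\tau)$. Now write
\[1-\frac{\chi}{\Phi(-k^2)}=\frac{k^2+\kappa^2}{k^2+1}\,Y(k),\qquad Y(k)=\frac{k^2+1}{\Phi(-k^2)}\cdot\frac{\Phi(-k^2)-\Phi(\tilde\kappa^2)}{k^2+\tilde\kappa^2}.\]
Since $\int_\R\log\frac{k^2+\kappa^2}{k^2+1}\,\dd k=2\pi(\kappa-1)$, on both sides of $\rho=1/2$ we get
\[\psi_\Gamma(\rho,\tau)=\frac{\tilde\kappa-1}2+\frac1{4\pi}\int_\R\log Y(k)\,\dd k.\]
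The function $Y$ is positive and jointly analytic. It equals $1+O(k^{-2})$ uniformly for $\tau\in[0,1]$ and for $(\rho,\Gamma)$ in a small complex neighbourhood of a given point. So $\Psi_\Gamma(\rho)$ is analytic. For $\Gamma=\infty$ the same argument applies at $\tau=1$, and $\Psi_\infty(\rho)=2\psi_\infty(\rho,1)$ by scaling.

Finally, $\psi_\Gamma(\rho,\tau)=\Gamma\psi_1(\rho,\Gamma^2\tau)$. The function $\psi_1(\rho,\cdot)$ is continuous at $0$, where $Y=1$ and $\tilde\kappa=\mu$. Its value there is $(\mu-1)/2=-\rho$.
\end{proof}

\subsection{The half-space}

\begin{thm}\label{thm:half}
If $r=r(t)$ is bounded and $r\sqrt t\to\Gamma\in(0,\infty]$, then $t^{-1/2}\log G_t(\rho)\to\Psi_\Gamma(\rho)$ for every $\rho<1$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:continuation} and Lemma~\ref{lm:analytic}, it suffices to treat small $\rho>0$. We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms.

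\smallskip\noindent\textbf{(i)} \emph{Only the first term of \eqref{eq:K} contributes.} Let $\pi_j(y)=\e^{-y}y^j/j!$. Then
\[M(y,y')=\sum_{j\ge0}\pi_j(y)\pi_j(y'),\]
so $M=UU^*$, where $U:\ell^2\to L^2(0,t)$ has columns $\pi_j$. It follows that
\begin{equation}\label{eq:M bounds}
\int_0^\infty M(y,y')\,\dd y'=1,\qquad M(y,y')\le\max_j\pi_j(y)\le Cy^{-1/2}.
\end{equation}
Hence $\|U\|^2=\|M\|\le1$ and $\|U\|_2^2=\tr M=O(\sqrt t)$. Also $\|S\|\le1$, and $2r\|e_r\|^2\le1$. By Parseval's identity,
\[\int_0^\infty\sum_j\pi_j'(y)^2\,\dd y=\int_0^\infty\dd y\int_{-\pi}^{\pi}\frac{\dd\varphi}{2\pi}\,|1-\e^{\mathrm i\varphi}|^2\,\e^{-y|1-\e^{\mathrm i\varphi}|^2}=1.\]
Integration by parts gives $r(I-S)f=Sf'+rf(0)e_r$, so $\|r(I-S)U\|_2\le1+\sqrt{r/2}$. Consequently $K-\chi SMS^*$ has operator norm $O(\rho)$, uniformly in $t$, and trace norm $O(t^{1/4})$. For small $\rho$ both $K$ and $\chi SMS^*$ have norm at most $1/2$, and Theorem~\ref{thm:fredholm} yields
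\begin{equation}\label{eq:trace series}
2\log G_t(\rho)=-\sum_{m\ge1}\frac{\chi^m}m\tr\big[(SMS^*)^m\big]+O(t^{1/4}).
\end{equation}

\smallskip\noindent\textbf{(ii)} \emph{Asymptotics of the traces.} We read the traces as return densities, in the manner of Kac \cite{Kac54}. Let $\Pi=S^*S(MS^*S)^{m-1}$. By cyclicity and symmetry,
\[t^{-1/2}\tr\big[(SMS^*)^m\big]=\int_0^1\dd\tau\int_0^t\Pi(\tau t,y)\,\sqrt t\,M(\tau t,y)\,\dd y.\]
Here $\Pi(\tau t,\cdot)$ is the density of a Markov chain started at $\tau t$ and killed on leaving $(0,t)$. A step $S^*$ adds an exponential variable of rate $r$, a step $S$ subtracts one, and a step $M$ from $y$ has density $M(y,\cdot)$.

Fix $\tau\in(0,1)$. Since $I_0(x)\sim\e^x/\sqrt{2\pi x}$,
\[\sqrt t\,M\big(\tau t+u\sqrt t,\,\tau t+u'\sqrt t\big)\longrightarrow(4\pi\tau)^{-1/2}\,\e^{-(u-u')^2/4\tau}\]
locally uniformly in $u,u'$. So the chain survives with probability tending to one. Its displacement divided by $\sqrt t$ converges in law, and the limit has characteristic function $\e^{-(m-1)\tau k^2}(1+k^2/\Gamma^2)^{-m}$. By \eqref{eq:M bounds} we have $\sqrt t\,M(\tau t,y)\le C\tau^{-1/2}$. Dominated convergence and Fourier inversion now give
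\[t^{-1/2}\tr\big[(SMS^*)^m\big]\longrightarrow\int_0^1\dd\tau\int_\R\frac{\dd k}{2\pi}\Big(\frac{\e^{-\tau k^2}}{1+k^2/\Gamma^2}\Big)^m.\]
Each trace lies between $0$ and $\tr M$, so we may pass to the limit term by term in \eqref{eq:trace series}. The resulting series sums to $2\Psi_\Gamma(\rho)$.
\end{proof}

\begin{cor}\label{cor:current}
The limits \eqref{eq:current} and \eqref{eq:persistence} hold. In the setting of \eqref{eq:current}, $Q_t/\sqrt t$ satisfies a large deviation principle at speed $\sqrt t$, whose rate function is the Legendre transform of $\lambda\mapsto\Psi_\Gamma(-\omega)$.
\end{cor}

\begin{proof}
Since $\omega>-1$, the limit \eqref{eq:current} follows from Lemma~\ref{lm:dictionary} and Theorem~\ref{thm:half}. It is finite and differentiable in $\lambda$ by Lemma~\ref{lm:analytic}, so the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ98} applies.

As long as the origin of $\Z$ is empty, the two sides evolve as independent copies of SSEP on $\N$, and the origin is filled at rate $\eta_s(-1)+\eta_s(1)$. By \eqref{eq:laplace}, $\PP(T_t=0)=(1-\rho)G_t(\rho)^2$ with $r=1$. This gives \eqref{eq:persistence}.
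\end{proof}

\subsection{The full space}
Once particles are allowed to cross the origin, the two sides are no longer independent. The next lemma says that their interaction does not contribute at order $\sqrt t$. Its proof occupies Section~\ref{sec:folding}.

\begin{lm}[Folding]\label{lm:folding}
Let $r=\Gamma/\sqrt t$ with $0<\Gamma<\infty$, and let $0<\rho\le1/12$. Then
\[\log G_t^{\Z,\{0,1\}}(\rho)=2\log G_t(\rho)+o(\sqrt t)\qquad\text{as }t\to\infty.\]
\end{lm}

\begin{thm}\label{thm:occupation}
For SSEP on $\Z$ at density $\rho\in(0,1)$ and every $\lambda\in\R$, $t^{-1/2}\log\E_\rho[\e^{\lambda T_t/\sqrt t}]$ converges to the function $F_\rho(\lambda)$ of \eqref{eq:F}. The variable $T_t/t$ satisfies a large deviation principle at speed $\sqrt t$, whose rate function is the Legendre transform of $F_\rho$.
\end{thm}

\begin{proof}
Let $\lambda<0$, $\Gamma=|\lambda|/2$ and $r=\Gamma/\sqrt t$. By Lemma~\ref{lm:folding} and Theorem~\ref{thm:half},
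\begin{equation}\label{eq:two site}
t^{-1/2}\log G_t^{\Z,\{0,1\}}(\rho)\longrightarrow2\Psi_\Gamma(\rho)
\end{equation}
for $0<\rho\le1/12$. Proposition~\ref{prop:continuation} extends this to all $\rho<1$.

Put $A_t=\int_0^t(\eta_s(0)-\eta_s(1))\,\dd s$, so that $G_t^{\Z,\{0,1\}}(\rho)=\E_\rho[\e^{-2rT_t+rA_t}]$ by \eqref{eq:laplace}. On a finite interval the generator is a sum of non-positive self-adjoint operators $P_x-1$, one for each bond. For real $c$, the largest eigenvalue of $P_0-1+c(\eta(0)-\eta(1))$ is $\sqrt{1+c^2}-1\le c^2/2$. The Feynman--Kac formula gives $\E_\rho[\e^{cA_t}]\le\e^{c^2t/2}$, and this bound passes to $\Z$. Hence
\[\PP\big(|A_t|>t^{7/8}\big)\le2\exp\big(-t^{3/4}/2\big).\]
Both $\e^{-2rT_t}$ and $\e^{-2rT_t+rA_t}$ lie in $[\e^{-2\Gamma\sqrt t},1]$, so this event is negligible in both expectations. Outside it, $r|A_t|=o(\sqrt t)$. So \eqref{eq:two site} proves \eqref{eq:F} for $\lambda<0$. Interchanging particles and holes replaces $(T_t,\rho)$ by $(t-T_t,1-\rho)$, which gives the case $\lambda>0$.

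By Lemma~\ref{lm:analytic}, $F_\rho$ is analytic away from $0$ and has derivative $\rho$ at $0$. Being finite and differentiable on $\R$, it satisfies the hypotheses of the G\"artner--Ellis theorem.
\end{proof}

\section{Details of the folding proof}\label{sec:folding}

We prove Lemma~\ref{lm:folding} by letting the density vary from site to site. The logarithms of the two generating functions then satisfy the same first-order equation, up to a term involving nearest-neighbour covariances. We show that this term is small and integrate along characteristics.

\subsection{Preliminary results}
In this subsection $\Lambda$ is finite. For $p\in[0,\frac12]^\Lambda$ define
\[\mathcal G_s(p)=\E\Big[\prod_{x\in\Lambda}(1-p_x)^{\zeta_s(x)}\Big],\]
and let $\PP^p$ be the law of $\zeta_s$ reweighted by this product. With $\partial_x=\partial/\partial p_x$, put $v_x=p_{x+1}-p_x$ and
\begin{align*}
u_x&=-\partial_x\log\mathcal G_s=\frac{\PP^p(\zeta_s(x)=1)}{1-p_x},\\
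c_x&=\partial_x\partial_{x+1}\log\mathcal G_s=\frac{\Cov^p(\zeta_s(x),\zeta_s(x+1))}{(1-p_x)(1-p_{x+1})}.
\end{align*}
Then $0\le u_x\le2$ and $-1\le c_x\le0$, the last inequality by Lemma~\ref{lm:stable} and (S2).

The polynomial $\mathcal G_s$ is affine in each variable. Interchanging $p_x$ and $p_{x+1}$ therefore changes it by $v_x(\partial_x-\partial_{x+1})\mathcal G_s-v_x^2\,\partial_x\partial_{x+1}\mathcal G_s$. A source at $x$ contributes $-rp_x\mathcal G_s|_{p_x=1}$ to its time derivative. So the Kolmogorov equation takes the form
\begin{equation}\label{eq:HJ}
\begin{split}
\partial_s\log\mathcal G_s={}&\sum_{x}\Big[v_x(u_{x+1}-u_x)-v_x^2(u_xu_{x+1}+c_x)\Big]\\
&-r\sum_{x\in B}p_x\big[1-(1-p_x)u_x\big],
\end{split}
\end{equation}
where the first sum runs over the bonds $(x,x+1)$ of $\Lambda$.

\begin{lm}\label{lm:covariance}
For every $\varepsilon>0$ there are $\theta,r_0>0$ with the following property. If $|\Lambda|\ge\theta$, $s\ge\theta$, $r\le r_0$, and $p\in[0,\frac12]^\Lambda$ satisfies $\sum_xv_x^2\le2r$, then $|c_x|\le\varepsilon$ for every bond.
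\end{lm}

\begin{proof}
Only a lower bound on the covariance is needed. Let $\zeta'$ be SSEP on $\Lambda$ without sources, started from a deterministic configuration $\xi$, and let $\mathbb Q_\xi$ be the law of $\zeta'_\theta$. We prove the bound for mixtures of the $\mathbb Q_\xi$, and then show that $\PP^p$ is close to such a mixture.

\smallskip\noindent\textbf{(i)} \emph{Mixtures.} Let $H_\sigma$ be the transition matrix of a single label. By the method of images, for $\sigma\le\theta\le|\Lambda|$ both $H_\sigma(x,y)$ and $\sum_y|H_\sigma(x+1,y)-H_\sigma(x,y)|$ are at most $C(1+\sigma)^{-1/2}$. The mean $m_\sigma=H_\sigma\xi$ therefore satisfies
\[|m_\sigma(x+1)-m_\sigma(x)|\le C(1+\sigma)^{-1/2}.\]
The covariances of $\zeta'_\sigma$ at distinct sites vanish initially. They evolve under the generator of two exclusion particles, with the additional term $-(m_\sigma(y+1)-m_\sigma(y))^2$ at each adjacent pair $\{y,y+1\}$.

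Two exclusion particles started at $x$ and $x+1$ have density $g_\sigma=H_\sigma(x,\cdot)+H_\sigma(x+1,\cdot)$. Their occupation variables are negatively correlated, by Lemma~\ref{lm:stable} and (S2). So they are adjacent at time $\sigma$ with probability at most $\sum_yg_\sigma(y)g_\sigma(y+1)\le C(1+\sigma)^{-1/2}$. Duhamel's formula gives, for $\theta\ge2$,
\[\big|\Cov(\zeta'_\theta(x),\zeta'_\theta(x+1))\big|\le C\int_0^\theta\frac{\dd\sigma}{(1+\sigma)\sqrt{1+\theta-\sigma}}\le\frac{C\log\theta}{\sqrt\theta}.\]
Taking $\xi$ random adds the term $\Cov(m_\theta(x),m_\theta(x+1))$, which is at least $\operatorname{Var}(m_\theta(x))-C\theta^{-1/2}$. Under any mixture of the $\mathbb Q_\xi$, nearest-neighbour covariances are thus at least $-C\theta^{-1/2}\log\theta$, with $C$ an absolute constant.

\smallskip\noindent\textbf{(ii)} \emph{The effect of reweighting.} Let $h_x=\log(1-p_x)\in[-\log2,0]$, so that the weight defining $\PP^p$ is $\e^{h\cdot\zeta_s}$ and $\sum_x(h_{x+1}-h_x)^2\le8r$. Condition on $\zeta_{s-\theta}=\xi$, and run $\zeta'$ with the exchanges of the time interval $[s-\theta,s]$. The process
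\[X_\sigma=(H_{\theta-\sigma}h)\cdot\zeta'_\sigma,\qquad0\le\sigma\le\theta,\]
is a martingale. Its jump across a bond is bounded in absolute value by the increment of $H_{\theta-\sigma}h$ across that bond. These increments are at most $\log2$. The sum of their squares is at most $8r$, because the heat flow decreases the Dirichlet form. Since $\e^{2w}-1-2w\le8w^2$ for $|w|\le\log2$, the variable $Y=X_\theta-X_0$ satisfies $\E[\e^{2Y}]\le\e^{64r\theta}$. Also $\E[\e^Y]\ge1$ by Jensen's inequality, so
\[\E\big[(\e^Y-1)^2\big]\le\e^{64r\theta}-1.\]

We always have $\zeta_s\ge\zeta'_\theta$, and hence $W=\e^{h\cdot\zeta_s-X_0}\le\e^Y$. Both inequalities are equalities unless a source clock rings during $[s-\theta,s]$. That event is independent of $Y$ and has probability at most $2r\theta$. It follows that $\E|W-1|\to0$ as $r\to0$ with $\theta$ fixed, uniformly in $\xi$, $\Lambda$, $s$ and $p$. The reweighted conditional law of $\zeta_s$ is therefore within $o(1)$ of $\mathbb Q_\xi$ in total variation. Averaging over the reweighted law of $\xi$ shows that $\PP^p$ is within $o(1)$ of a mixture of the $\mathbb Q_\xi$.

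The lemma follows by choosing first $\theta$ large and then $r_0$ small.
\end{proof}

\subsection{Proof of the folding lemma}

\begin{proof}[Proof of Lemma~\ref{lm:folding}]
Fix $\varepsilon>0$, take $\theta$ and $r_0$ from Lemma~\ref{lm:covariance}, and assume that $r\le r_0$ and $L\ge\theta$. For $p\in[0,\rho]^L$, let $\hat p$ be its extension to $\{1-L,\dots,L\}$ defined by $\hat p_{1-x}=p_x$. Set
\begin{align*}
f^{(1)}(s,p)&=\log\mathcal G_s(p)&&\text{with }\Lambda=\{1,\dots,L\},\ B=\{1\},\\
f^{(2)}(s,p)&=\tfrac12\log\mathcal G_s(\hat p)&&\text{with }\Lambda=\{1-L,\dots,L\},\ B=\{0,1\}.
\end{align*}
Let $u^{(i)}_x$ and $c^{(i)}_x$, for $x\ge1$, be the corresponding quantities from the previous subsection.

\smallskip\noindent\textbf{(i)} \emph{A common equation.} By reflection symmetry, $u_x^{(i)}=-\partial_xf^{(i)}$ for both values of $i$. In the second system the central bond has $v_0=0$ and drops out of \eqref{eq:HJ}, while all other terms come in equal pairs. With the convention $v_0=v_L=0$, put
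\[\ell_x=v_x-v_{x-1}-rp_1(1-p_1)\ind_{x=1},\qquad1\le x\le L.\]
After a summation by parts, \eqref{eq:HJ} becomes, for $i=1,2$,
\[\partial_sf^{(i)}=-rp_1-\sum_{x=1}^L\ell_xu^{(i)}_x-\sum_{x=1}^{L-1}v_x^2\big(u^{(i)}_xu^{(i)}_{x+1}+c^{(i)}_x\big).\]
Let $\Delta=f^{(1)}-f^{(2)}$, $\bar u=\frac12(u^{(1)}+u^{(2)})$ and $b_x=v_x^2\bar u_{x+1}+v_{x-1}^2\bar u_{x-1}$. Subtracting the two equations gives
\begin{equation}\label{eq:transport}
\partial_s\Delta=\sum_x(\ell_x+b_x)\,\partial_x\Delta-\sum_xv_x^2\big(c^{(1)}_x-c^{(2)}_x\big),\qquad\Delta(0,\cdot)=0.
\end{equation}

\smallskip\noindent\textbf{(ii)} \emph{The characteristic.} Let $p(\sigma)$, $0\le\sigma\le t$, solve $\dot p=\ell+b$ with $p(0)=(\rho,\dots,\rho)$, where $\bar u$ is evaluated at $(t-\sigma,p(\sigma))$. Explicitly,
\[\dot p_x=v_x(1+v_x\bar u_{x+1})-v_{x-1}(1-v_{x-1}\bar u_{x-1})-rp_1(1-p_1)\ind_{x=1}.\]
On the cube $[0,\rho]^L$ the factors multiplying $v_x$ and $v_{x-1}$ are at least $1-2\rho>0$. So $\dot p_x\ge0$ when $p_x=0$, and $\dot p_x\le0$ when $p_x=\rho$. The vector field is smooth, and hence the solution exists up to time $t$ and stays in the cube.

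\smallskip\noindent\textbf{(iii)} \emph{An energy bound.} Observe that $-\ell$ is the gradient of
\[\mathcal E(p)=\frac12\sum_xv_x^2+r\Big(\frac{p_1^2}2-\frac{p_1^3}3\Big).\]
Write $|\cdot|$ for the Euclidean norm. Summation by parts and the Cauchy--Schwarz inequality give
\begin{align*}
\sum_xv_x^4=\sum_{x=2}^L(p_x-p_1)(v_{x-1}^3-v_x^3)&\le\frac{3\rho}2\sum_{x=2}^L|\ell_x|\,(v_{x-1}^2+v_x^2)\\
&\le3\rho\,|\ell|\Big(\sum_xv_x^4\Big)^{1/2}.
\end{align*}
Therefore $|b|\le4(\sum_xv_x^4)^{1/2}\le12\rho|\ell|\le|\ell|$, and $\frac{\dd}{\dd\sigma}\mathcal E=-\ell\cdot(\ell+b)\le0$. Along the whole characteristic we thus have
\[\sum_xv_x^2\le2\mathcal E(p(0))\le r.\]
In particular Lemma~\ref{lm:covariance} applies to both $p(\sigma)$ and $\hat p(\sigma)$ whenever $t-\sigma\ge\theta$.

\smallskip\noindent\textbf{(iv)} \emph{Conclusion.} By \eqref{eq:transport},
\[\frac{\dd}{\dd\sigma}\Delta(t-\sigma,p(\sigma))=\sum_xv_x^2\big(c_x^{(1)}-c_x^{(2)}\big).\]
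The numbers $c_x^{(i)}$ lie in $[-\varepsilon,0]$ when $t-\sigma\ge\theta$, and in $[-1,0]$ at all times. Integrating over $[0,t]$ gives $|\Delta(t,p(0))|\le r(\varepsilon t+\theta)$. This bound does not depend on $L$. Letting $L\to\infty$ as in the proof of Proposition~\ref{prop:continuation}, we obtain
\[\Big|\log G_t(\rho)-\tfrac12\log G_t^{\Z,\{0,1\}}(\rho)\Big|\le\varepsilon\Gamma\sqrt t+\frac{\theta\Gamma}{\sqrt t}\]
for all large $t$. Since $\varepsilon$ was arbitrary, the lemma is proved.
\end{proof}

\appendix
\section{Two Pfaffian identities}
Let $n$ be even. Schur's identity \cite{Sch11}, which becomes that of Stembridge \cite{Ste90} under a M\"obius change of variables, states that
\begin{equation}\label{eq:schur}
\Pf\Big[\frac{a_i-a_j}{a_i+a_j}\Big]_{1\le i,j\le n}=\prod_{1\le i<j\le n}\frac{a_i-a_j}{a_i+a_j}.
\end{equation}
Next, for any skew-symmetric $n\times n$ matrix $A$ and any vector $w$,
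\begin{equation}\label{eq:rank one}
\det(A+ww^T)=\det A=(\Pf A)^2.
\end{equation}
Indeed, for invertible $A$ the left hand side equals $(1+w^TA^{-1}w)\det A$, and $w^TA^{-1}w=0$ because $A^{-1}$ is skew-symmetric. The general case follows by continuity.

\begin{thebibliography}{dGMRW25}

\bibitem[Arr85]{Arr85} R.~Arratia. Symmetric exclusion processes: a comparison inequality and a large deviation result. \emph{Ann. Probab.}, 13:53--61, 1985.

\bibitem[BBCW18]{BBCW18} G.~Barraquand, A.~Borodin, I.~Corwin, and M.~Wheeler. Stochastic six-vertex model in a half-quadrant and half-line open ASEP. \emph{Duke Math. J.}, 167(13), 2018.

\bibitem[BBL09]{BBL09} J.~Borcea, P.~Br\"and\'en, and T.~M. Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.}, 22:521--567, 2009.

\bibitem[BFK23]{BFK23} R.~E. Behrend, I.~Fischer, and C.~Koutschan. Diagonally symmetric alternating sign matrices, 2023. arXiv:2309.08446.

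\bibitem[CG84]{CG84} J.~T. Cox and D.~Griffeath. Large deviations for Poisson systems of independent random walks. \emph{Z. Wahrsch. Verw. Gebiete}, 66:543--558, 1984.

\bibitem[CLL04]{CLL04} C.-C. Chang, C.~Landim, and T.-Y. Lee. Occupation time large deviations of two-dimensional symmetric simple exclusion process. \emph{Ann. Probab.}, 32:661--691, 2004.

\bibitem[DG09]{DG09} B.~Derrida and A.~Gerschenfeld. Current fluctuations of the one dimensional symmetric simple exclusion process with step initial condition. \emph{J. Stat. Phys.}, 136:1--15, 2009.

\bibitem[dGMRW25]{dGMRW25} J.~de~Gier, W.~Mead, D.~Remenik, and M.~Wheeler. Pfaffian transition probability and correlation kernel of TASEP in half-space, 2025. arXiv:2512.02286.

\bibitem[DZ98]{DZ98} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Springer, second edition, 1998.

\bibitem[GdGMW25]{GdGMW25} A.~Garbali, J.~de~Gier, W.~Mead, and M.~Wheeler. Symmetric functions from the six-vertex model in half-space. \emph{Ann. Henri Poincar\'e}, 26:2557--2624, 2025.

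\bibitem[GMMSB24]{GMMSB24} A.~Grabsch, H.~Moriya, K.~Mallick, T.~Sasamoto, and O.~B\'enichou. Semi-infinite simple exclusion process: from current fluctuations to target survival. \emph{Phys. Rev. Lett.}, 133:117102, 2024.

\bibitem[He24]{He24} J.~He. Boundary current fluctuations for the half-space ASEP and six-vertex model. \emph{Proc. Lond. Math. Soc.}, 128:e12585, 2024.

\bibitem[IMS21]{IMS21} T.~Imamura, K.~Mallick, and T.~Sasamoto. Distribution of a tagged particle position in the one-dimensional symmetric simple exclusion process with two-sided Bernoulli initial condition. \emph{Commun. Math. Phys.}, 384:1409--1444, 2021.

\bibitem[Kac54]{Kac54} M.~Kac. Toeplitz matrices, translation kernels and a related problem in probability theory. \emph{Duke Math. J.}, 21:501--509, 1954.

\bibitem[Kip87]{Kip87} C.~Kipnis. Fluctuations des temps d'occupation d'un site dans l'exclusion simple sym\'etrique. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 23:21--35, 1987.

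\bibitem[Kup02]{Kup02} G.~Kuperberg. Symmetry classes of alternating-sign matrices under one roof. \emph{Ann. of Math.}, 156:835--866, 2002.

\bibitem[Lan92]{Lan92} C.~Landim. Occupation time large deviations for the symmetric simple exclusion process. \emph{Ann. Probab.}, 20:206--231, 1992.

\bibitem[MMS22]{MMS22} K.~Mallick, H.~Moriya, and T.~Sasamoto. Exact solution of the macroscopic fluctuation theory for the symmetric exclusion process. \emph{Phys. Rev. Lett.}, 129:040601, 2022.

\bibitem[MVK14]{MVK14} B.~Meerson, A.~Vilenkin, and P.~L. Krapivsky. Survival of a static target in a gas of diffusing particles with exclusion. \emph{Phys. Rev. E}, 90:022120, 2014.

\bibitem[Sch11]{Sch11} I.~Schur. \"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen. \emph{J. Reine Angew. Math.}, 139:155--250, 1911.

\bibitem[SM24]{SM24} N.~R. Smith and B.~Meerson. Macroscopic fluctuation theory of local time in lattice gases. \emph{Physica A}, 639:129616, 2024.

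\bibitem[SSJS24]{SSJS24} K.~Sharma, S.~Saha, S.~Jangid, and T.~Sadhu. Large deviations of current for the symmetric simple exclusion process on a semi-infinite line, and on an infinite line with a slow bond, 2024. arXiv:2405.00654.

\bibitem[Ste90]{Ste90} J.~R. Stembridge. Nonintersecting paths, Pfaffians, and plane partitions. \emph{Adv. Math.}, 83:96--131, 1990.

\end{thebibliography}
\end{document}
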